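\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\renewcommand{\o}{\mathcal{O}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\St}{\widetilde{S}}
\newcommand{\Yb}{\overline{Y}}

\begin{document}

\title{Birational Rigidity of 3-fold Conic Bundles\\ with Discriminant of Degree 7 and 8}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Brown, Corti and Zucconi divided the standard conic bundles over $\p^2$ with discriminant of degree 7 into four families. They found a second Mori fibre space model for three of them and left the fourth open. We prove that a general member of the fourth family is birationally rigid, and that some nonsingular members are not. More generally, a general standard conic bundle with nonempty discriminant in a scroll over $\p^2$ is rigid if and only if $-K$ is not in the interior of its mobile cone. This applies in particular to a general quartic 3-fold with a double line.
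\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Conic bundles in scrolls}

We work over $\C$ and use the terminology of \cite{BCZ}. Thus a Mori fibre space (Mfs) is \emph{birationally rigid} if every Mfs birational to it is square birational to it. It satisfies \emph{condition~$(\ast)$} if $-K$ is not in the interior of its mobile cone.

Fix integers $d_1\ge d_2\ge d_3\ge 0$ of the same parity, with $d_2>0$. The \emph{family $(d_1,d_2,d_3)$} consists of the hypersurfaces
\[
X=\bigl((x,y,z)\,A\;{}^t(x,y,z)=0\bigr),\qquad
A=\begin{pmatrix} a&b_1&b_2\\ b_1&l_0&l_1\\ b_2&l_1&l_2\end{pmatrix},
\]
in a scroll over $\p^2$, where the $(i,j)$ entry of $A$ is a form of degree $(d_i+d_j)/2$. A general member is a standard conic bundle, with nonsingular discriminant $\Delta=\det A$ of degree $d=\sum d_i$. Any other choice of degrees forces a rational section. Throughout, we use the same letter for a curve and its equation.

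\subsection{Known criteria and conjectures}

Sarkisov's criterion \cite{Sar} shows that a standard conic bundle over $\p^2$ is rigid if $d\ge12$. Corti \cite{Cor00} and Brown--Corti--Zucconi \cite[\S3.5]{BCZ} proposed conjectures that lower this to $d\ge9$; see also the survey \cite{Pro}. We know of no earlier rigid example with $d\le 8$.

The main result of \cite{BCZ} on conic bundles is their Table~1, which lists the four families with $d=7$. A general member of each of the first three is nonrigid. The fourth is $X_{2M+L}\subset\F(2,0,0)$, our family $(5,1,1)$. Its 2-ray game ends in a $K$-trivial divisorial contraction, and its rigidity is left as a question. A positive answer would follow from the conjecture in \cite[\S3.5]{BCZ} that $(\ast)$ implies rigidity.

\subsection{Results}

\begin{thm}\label{thm:7}
\textup{(a)} A general member of the family $(5,1,1)$ is birationally rigid.

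\textup{(b)} The family has members, with $X$ and $\Delta$ nonsingular, that are birational to a $dP_1$ fibration.
\end{thm}

Part (a) is the hardest case of the following criterion.

\begin{thm}\label{thm:all}
For a general member $X$ of the family $(d_1,d_2,d_3)$, the following are equivalent: $X$ is birationally rigid; $X$ satisfies condition~$(\ast)$; $d_1+d_3\ge6$.
\end{thm}

The substance of Theorem~\ref{thm:all} is in degrees 7 and 8. The family $(4,2,2)$ consists of the blowups of quartics along a double line, which Conte and Murre \cite{CM} proved to be irrational.

\begin{cor}
A general quartic 3-fold with a double line has exactly one model as a Mfs, up to square equivalence.
\end{cor}

The nonsingular members of the family $(5,1,1)$ all satisfy $(\ast)$, and they are all diffeomorphic. Hence Theorem~\ref{thm:7} also settles three conjectures of \cite[\S\S2, 3.5]{BCZ} in the negative.

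\begin{cor}
Condition~$(\ast)$ does not imply rigidity for all standard conic bundles over $\p^2$. Neither rigidity nor pliability is a topological invariant of nonsingular 3-fold Mfs.
\end{cor}

Cheltsov and Grinenko \cite{CG} showed earlier that rigidity can be lost under a small deformation of a singular Fano 3-fold. Here it is lost under specialisation, in a smooth family.

\subsection{The table and the method}

Table~\ref{tab:1} lists the rigid families that Sarkisov's criterion does not cover. In it $\pi_*\o(-K_X)=\bigoplus\o(e_i)$, where $e_i=3-(d-d_i)/2$. The number of moduli of $\Delta$ is $m$, its genus is $g$, and $\kappa=g+18-m$.

\begin{table}[ht]
\[
\begin{array}{|c|c|c|c|c|}
\hline
d&\text{family}&e_1,e_2,e_3&m&\kappa\\ \hline\hline
7&(5,1,1)&2,0,0&25&8\\ \hline
8&(6,2,0)&2,0,-1&33&6\\
&(4,2,2)&1,0,0&34&5\\ \hline
9&(7,1,1)&2,-1,-1&42&4\\
&(5,3,1)&1,0,-1&42&4\\
&(3,3,3)&0,0,0&43&3\\ \hline
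10&\text{four families}&&\ge51&\le3\\ \hline
11&\text{four families}&&\ge61&\le2\\ \hline
\end{array}
\]
\caption{Families with $d\le11$ whose general member is rigid\label{tab:1}}
\end{table}

A nonsquare link need not start from $X$. It starts from some conic bundle $X'/S$ square birational to $X$, and neither $S$ nor the singularities of $X'$ are known in advance. A count of moduli, carried out in the Appendix, shows that $|-K_{X'}|$ is at least a pencil. Its members are double covers of $S$ whose branch curves are everywhere tangent to $\Delta$. If these branch curves are plane sextics, we can move the pencil to $X$ and compare the two models explicitly. If not, we bound their moduli by the periods of K3 surfaces, in the spirit of \cite{Bea04}.

We do not describe the open set in Theorem~\ref{thm:all} explicitly, and we do not classify the nonrigid special members.

\section{Links from a conic bundle}

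In Sections 2--4, $X$ belongs to a family with $d_1+d_3\ge6$, so $d\ge 7$, and $\Delta$ is nonsingular. We write $h$ for the class of a line, and $\eta$ for the 2-torsion line bundle of the double cover of $\Delta$. Since this cover is \'etale, $\Delta$ is the only divisor over $\p^2$ along which the generic conic is ramified. So the discriminant $\Delta_S$ of any Mfs $X'/S$ square birational to $X/\p^2$ is the birational transform of $\Delta$.

On any iterated blowup of $\p^2$, the divisor $\Delta+K-(d-3)h$ is equivalent to a sum of exceptional curves. Hence
\begin{equation}\label{eq:nef}
\Delta\cdot N\ge (d-3)\,h\cdot N-K\cdot N\qquad\text{for every nef }N.
\end{equation}
For the same reason, the adjoint system $|2K+\Delta|$ recovers the map to $\p^2$.

\subsection{Linking models}

\begin{dfn}
A \emph{linking model} of $X$ is a Mfs $\pi\colon X'\to S$, square birational to $X/\p^2$ and with $\rho(S)=1$, which is isomorphic in codimension~1 to a $\q$-factorial terminal 3-fold $Y$ such that $-K_Y$ is nef and big and the anticanonical morphism $Y\to\Yb$ contracts no divisor.
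\end{dfn}

In particular, $-K_{X'}$ is in the interior of the mobile cone.

\begin{lem}\label{lem:link}
If $X$ is nonrigid, then it has a linking model.
\end{lem}

\begin{proof}
By the Sarkisov program \cite{Cor95}, there is a link whose source $X'/S$ is square birational to $X/\p^2$ and whose target is not. A link over a surface is square. So this link lies over a curve or a point, and it begins with an isomorphism in codimension~1.

Suppose that it lies over a curve, and let $f$ be a general fibre of $S$ over that curve. The generic fibre of $X'$ over the curve is a del Pezzo surface of Picard rank~2. Its degree is $8-\Delta_S\cdot f$, which is at most $2$ by \eqref{eq:nef}. Its Geiser or Bertini involution exchanges its two extremal rays, so the target of the link is square birational to the source, a contradiction.

Thus $\rho(S)=1$. Both edges of the mobile cone define $K$-negative contractions of divisorial or fibering type, so $-K$ is in its interior. Take for $Y$ a model in the link on which $-K$ is nef.
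\end{proof}

\begin{pro}\label{pro:main}
A very general $X$ has no linking model.
\end{pro}

The proof occupies the rest of Sections 2--4. We fix a very general $X$ and suppose that it has a linking model.

\subsection{The base}\label{sec:base}

Put $Z=-4K_S-\Delta_S$, so that $Z\equiv\pi_*K_{X'}^2$. Intersecting with a mobile divisor of class $-K_{X'}-\pi^*(\text{small ample})$ gives:
\begin{equation}\label{eq:Z}
Z\text{ is ample, and so is }Z-2D\text{ whenever }-K_{X'}-\pi^*D\text{ is effective.}
\end{equation}
The surface $S$ has Du Val singularities \cite{MP}, so it is a Gorenstein del Pezzo surface of rank 1. Let $T\to S$ be its minimal resolution, and let $\p^2\leftarrow\St\to T$ be the minimal resolution of the birational map. Let $N$ be the pullback of $-K_S$ to $\St$, and put $k=h\cdot N$. Then $k\ge3$, with equality only if $\St=T$. By \eqref{eq:nef},
\begin{equation}\label{eq:k}
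0<Z\cdot N\le 3K_S^2-(d-3)k .
\end{equation}
Thus $d\le11$ and $K_S^2\ge5$. By \cite{MZ}, $S$ is $\p^2$, $\p(1,1,2)$, $\p(1,2,3)$ or the quintic surface with an $A_4$ point. We call $(K_S^2,k)$ the \emph{type} of the model. Since $3\mid k$ for $\p^2$ and $2\mid k$ for $\p(1,1,2)$, the possible types are as follows.
\begin{description}
\item[$(9,3)$] $S$ is the original plane.
\item[$(8,4)$] $\St$ is the blowup of a chain of two infinitely near points. The line $\ell$ through them is contracted to a nonsingular point $o$ of the cone $S$.
\item[$(6,3)$, $(5,3)$] $\St=T$ has a single $-1$-curve. It is the blowup of a chain of three or four infinitely near points, the first three on a line $\ell$.
\item[$(6,4)$] $d=7$ and $N=4h-2E_1-2E_2-E_3-E_4$. The map $\St\to T$ contracts the line $\ell=h-E_1-E_2$ to a point $o$. Since $Z\cdot N>0$, the first two base points lie on $\Delta$.
\item[$(9,6)$] $d=7$ and $\p^2\dashrightarrow S$ is a quadratic transformation. Since $Z\cdot N>0$, all three base points lie on $\Delta$.
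\end{description}
On each of the four surfaces, a divisor $D$ that moves has $D^2\ge1/2$ and $-K_S\cdot D\ge2$.

\subsection{Anticanonical sections}

Let $\K=\C(\p^2)$. Let $\V$ be the 3-dimensional $\K$-vector space of rational sections of $-K_X$ that are regular on the generic fibre. A vector field on a conic has a discriminant. This defines a quadratic form $B$ on $\V$, with values in the rational sections of $-2K$ of the base. The surface $\varphi=0$ is birational to the double cover given by $\sqrt{B(\varphi)}$. The generic conic has no $\K$-point, so $B$ is anisotropic. Up to sign, every isometry of $\V$ comes from an automorphism of the generic conic. We may therefore change the identification of $X'$ with $X$ by an isometry.

The reflexive sheaf $F'=\pi_*\o(-K_{X'})$ gives a lattice in $\V$ along each curve of $S$, and these lattices determine $X'$. Along a curve other than $\Delta_S$, the lattice is unimodular. Along $\Delta_S$ it consists of all $\varphi$ with $B(\varphi)$ regular; there $B$ has rank~1 modulo $\Delta_S$, and determinant $\Delta_S^2$. Hence $\det F'=-3K_S-\Delta_S$. Conversely, over a nonsingular surface on which $\Delta$ is nonsingular, a reflexive sheaf $F$ with such lattices defines a nonsingular conic bundle in $\p(F)$.

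Put $V=H^0(X',-K_{X'})$. The \emph{rank} of a subspace of $V$ is the dimension of its $\K$-span. For $\varphi,\psi\in V$ we have
\[
B(\varphi)B(\psi)-B(\varphi,\psi)^2=\Delta_S\cdot\theta(\varphi,\psi),\qquad\theta(\varphi,\psi)\in H^0(S,Z).
\]
Here $\theta$ is a regular quadratic form in $\varphi\wedge\psi$, and it is nonzero if $\varphi\wedge\psi\ne0$.

On $X$ itself, $F=\pi_*\o(-K_X)=\o(e_1)x\oplus\o(e_2)y\oplus\o(e_3)z$, and $B$ is given by the adjugate matrix of $A$. We put $V_X=H^0(F)$ and $Q=B(x)=l_0l_2-l_1^2$. The curve $Q$ is nonsingular.

\begin{lem}\label{lem:witt}
Let $U\subset\V$ be a $\C$-subspace such that $B(\varphi)$ is regular on $\p^2$, that is, a sextic form, for all $\varphi\in U$. Then an isometry of $\V$ takes $U$ into $V_X$.
\end{lem}

\begin{proof}
The matrix $A$ gives an exact sequence
\[
0\to F^\vee(6-d)\to F\xrightarrow{s}\eta(3)\to0,
\]
with $s(\varphi)^2=B(\varphi)|_\Delta$. It follows that $V_X=H^0(\eta(3))$. For $\varphi\in U$, the rational section $s(\varphi)$ is regular because its square is. So $s(\varphi)=s(\varphi^*)$ for a unique $\varphi^*\in V_X$. The sextics $B(\varphi)$ and $B(\varphi^*)$ agree on $\Delta$, so they are equal. Since $B$ is anisotropic, $\varphi\mapsto\varphi^*$ respects $\K$-linear relations. Witt's theorem extends it to $\V$.
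\end{proof}

\begin{lem}\label{lem:lattice}
Let $\Lambda$ be a unimodular lattice along a curve $C$ with local equation $t$. Suppose that $x$ has a pole of order $c>0$ with respect to $\Lambda$, and that $B(x)$ is regular along $C$. After completion, $\Lambda$ has a basis $\xi^2,\xi\zeta,\zeta^2$, where $\xi,\zeta$ are coordinates on the conic, such that the unimodular lattice
\[
\Lambda_0=\langle t^{-c}\xi^2,\ \xi\zeta,\ t^c\zeta^2\rangle
\]
contains $x$, and contains every $\varphi\in\Lambda$ with $B(x,\varphi)$ regular.
\end{lem}

\begin{proof}
The vector $t^cx$ is primitive, and isotropic modulo $t$. So the conic splits over the completion. Completing the square gives $t^cx=\xi^2+t^{2c}\alpha\zeta^2$ up to a unit, with $\alpha$ regular. If $B(x,\varphi)$ is regular, then $t^c$ divides the coefficient of $\zeta^2$ in $\varphi$.
\end{proof}

The two models differ by $c$ elementary transformations. On the model of $\Lambda_0$, we denote by $\Gamma$ the section $t=t^c\zeta/\xi=0$ over $C$. Every element of $\Lambda\cap\Lambda_0$ vanishes on $\Gamma$, and $x$ does not.

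\begin{lem}\label{lem:sing}
Let $s\in S$ be a point of type $A_{r-1}$, with $r=2$ or $3$.
\begin{itemize}
\item[(a)] If $s\notin\Delta_S$, then $X'$ is $(\p^1\times\C^2)/\mu_r$ near $s$, with nontrivial action on $\p^1$. Moreover $\theta(\varphi,\psi)$ vanishes at $s$ for all $\varphi,\psi\in V$.
\item[(b)] If $s\in\Delta_S$, then the preimage of $\Delta_S$ in the local cover $\C^2$ is singular.
\end{itemize}
\end{lem}

\begin{proof}
Suppose that the preimage of $\Delta_S$ is empty or nonsingular. Then $X'$ is locally the quotient of a nonsingular conic bundle over $\C^2$. As $X'$ is terminal, $\mu_r$ has isolated fixed points. In (a) it therefore acts nontrivially on the central fibre. That fibre has only one invariant vector field up to scale, so $\varphi\wedge\psi$ vanishes at $s$.

In (b), there are coordinates $\xi,\zeta,v$ at the node of the central fibre such that $u=\xi\zeta$ and $v$ are coordinates on $\C^2$, of weights $1$ and $-1$. If $r=2$, an involution with an isolated fixed point leaves $\xi\zeta$ invariant, which is absurd. If $r=3$, the weights must be $(2,2,2)$, which is not terminal.
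\end{proof}

In types $(8,4)$ and $(6,3)$, part (b) shows that the number of base points on $\Delta$ is not 1. In particular, $\Delta_S$ avoids the vertex of the cone.

\subsection{Basic numerology}

Put $\nu=\dim V$. Put $\sigma=\sum(r-1)$, where the sum is over the basket of points $\frac1r(1,-1,b)$ of $Y$. Riemann--Roch \cite{YPG} gives
\begin{equation}\label{eq:RR}
0<-K_Y^3=2(\nu-3)+\sum\frac{b(r-b)}r\le2(\nu-3)+\frac\sigma2 .
\end{equation}

The pair $(\Delta,\eta)$ determines $A$ up to $\Aut F$. Indeed the cofactors of $A$ have degree $<d$, and they restrict to the products of the generators of $\bigoplus H^0(\eta(n))$. (If $d_3=0$, first split off the constant entry.) So $\Delta$ has
\[
m=\sum_{i\le j}h^0\Bigl(\o\bigl(\tfrac{d_i+d_j}2\bigr)\Bigr)-\sum_{i,j}h^0\Bigl(\o\bigl(\tfrac{d_i-d_j}2\bigr)\Bigr)-8
\]
moduli. This gives Table~\ref{tab:1}. For the family $(5,1,1)$ the codimension among septics is 2, rather than 1 as stated in \cite[\S3.3.4]{BCZ}.

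\begin{lem}\label{lem:kappa}
$\nu+\sigma\le\kappa$.
\end{lem}

\begin{proof}
We apply Proposition~\ref{pro:moduli} of the Appendix to $\Yb$, whose class group has rank 2. The mobile cone has two edges, so $\Yb$ determines $\Delta$ up to two choices. As $X$ is very general, $\Yb$ spreads out to a family with at least $m$ moduli. It has no vector fields: otherwise it would be ruled, hence rational, contrary to \cite{Bea77}.

It remains to find the coefficient of $u^2v$ in the Hodge--Deligne polynomial. Points and rational curves do not contribute, so we may compute on $X'$ and discard finitely many fibres. The part over $S\setminus\Delta_S$ contributes $g$. The part over $\Delta_S$ contributes $-(2g-1)$, because the double cover of $\Delta$ has genus $2g-1$. The total is $-(g-1)$, so $m\le g+18-\nu-\sigma$.
\end{proof}

\begin{lem}\label{lem:num}
\begin{itemize}
\item[(a)] $\nu\ge2$. If $\nu=2$, then $\sigma\ge5$, $-K_Y^3\le1$ and $d=7$.
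\item[(b)] If $-K_{X'}-\pi^*D$ is effective, with $D$ ample, then $-K_Y^3>2D^2$.
\item[(c)] Suppose that $\nu\ge3$ and the type is not $(9,3)$. Then $d=7$ and the type is $(6,3)$ or $(8,4)$. In type $(8,4)$, $\Delta_S\in|\o(12)|$ and $-K_{X'}-\pi^*\o(1)$ is effective.
\item[(d)] If the type is not $(9,3)$, then $V$ has rank at least $2$.
\end{itemize}
\end{lem}

\begin{proof}
(a) follows from \eqref{eq:RR} and Lemma~\ref{lem:kappa}.

(b) On a common resolution, let $P$ and $D$ be the pullbacks of $-K_Y$ and $D$. Both are nef. Since $Y\to\Yb$ contracts no divisor, $P^3>P^2D$. The Hodge index inequality gives $(P^2D)^2\ge P^3\cdot PD^2$. So $P^3>PD^2$, and $PD^2$ is twice the self-intersection of $D$ on $S$.

(c) If $V$ has rank 1, then $-K_{X'}-\pi^*D$ is effective for a moving $D$, and $Z-2D$ is ample. If $V$ has rank 2, then the products $\varphi\wedge\psi$ span a linear system $|D|$ of positive dimension, times a fixed section of $\bigwedge^2F'(-D)$. Applying $\theta$ shows that $Z-2D$ is effective. If $V$ has rank 3, then $Z+K_S=\det F'$ is effective. In each case $Z\cdot N\ge4$. By \eqref{eq:k}, the type is $(8,4)$, or it is $(6,3)$ with $d=7$.

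In type $(8,4)$, $Z=\o(i)$ with $i\le4$. We claim that $F'(-1)$ has a section. This is clear if two independent elements of $V$ are proportional over $\K$, so suppose that they never are. If $V$ had rank 3, then $F'$ would be trivial, contrary to Lemma~\ref{lem:sing}(a). So three independent sections satisfy a relation $\sum r_j\varphi_j=0$, where the $r_j$ are linearly independent forms with no common factor. Now $r_3^2$ divides $\theta(\varphi_1,\varphi_2)$, and similarly for the others. So the $r_j$ have degree 2, and their squares are the values of $\theta$ up to a constant. By Lemma~\ref{lem:sing}(a) they vanish at the vertex. We may take them to be $u^2,uv,v^2$, and then $u$ divides $\varphi_3$. This proves the claim. By \eqref{eq:Z}, $i>2$. As $\Delta_S$ avoids the vertex, $i$ is even. So $i=4$ and $d=7$.

(d) If $V$ has rank 1, then $-K_{X'}-\pi^*D$ is effective with $h^0(D)\ge\nu$. By (a) and (b), $\nu\ge3$, so (c) applies. On $\p(1,1,2)$ we get $\deg D\ge2$ and $\deg Z=4$. On $\p(1,2,3)$ we get $\deg D\ge3$ and $\deg Z\le6$. Both contradict \eqref{eq:Z}.
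\end{proof}

\section{Linking models over the original plane}

In this section we exclude type $(9,3)$. By Lemma~\ref{lem:witt} we may assume that $V\subset V_X$. Let $q=\prod C^{c_C}$ be the polar divisor of $x$ with respect to $F'$, and let $c=\deg q$. Since $Q$ is reduced, $x$ has no zeros along curves. Hence
\[
V\cap\K x=H^0\bigl(\o(e_1-c)\bigr)\,qx .
\]

\paragraph{Step 1: $d\le8$, and either $c\le1$, or $c=2$ and $d=7$.}
Suppose that $d\ge8$, so that $\nu\ge3$. By \eqref{eq:RR}, $\kappa\ge4$. In the families $(7,1,1)$, $(5,3,1)$ and $(6,2,0)$, the multiples of $x$ have codimension at most 1 in $V_X$, so $c\le e_1-1$. In the first two this gives $-K_Y^3>2$ by Lemma~\ref{lem:num}(b), which contradicts \eqref{eq:RR} and $\kappa=4$. In the family $(4,2,2)$ the codimension is 2, so $c\le e_1=1$.

For $d=7$ we must show that $V\cap\K x\ne0$. If not, we can add multiples of $x$ to the coordinates $y,z$ so that $V=\langle y,z\rangle$. Put $\bar x=-x-2(b_1y+b_2z)/a$. The equation of $X$ reads
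\[
a\,x\bar x=l_0y^2+2l_1yz+l_2z^2,
\]
and the right side is regular on $X'$. View $x$ and $\bar x$ as rational sections of $-K_{X'}-2h$. The degrees of the vertical parts of their divisors add up to at least $-5$, so one of them is at least $-2$. Thus a nonzero $\K$-multiple of $x$ or $\bar x$ lies in $V$, which is absurd.

\paragraph{Step 2: a model on which $x$ is regular.}
Apply Lemma~\ref{lem:lattice} along each component of $q$. We get a vector bundle $F_0$ and a nonsingular conic bundle $X_0\subset\p(F_0)$. Since $V\subset V_X$, both $x$ and the elements of $V$ are regular on $X_0$.

Choose a mobile system $\mathcal H\subset|n(-K_{X'}-\tau h)|$ with $\tau>0$. For each component $C$ of $q$, let $nc_C\varepsilon_C$ be the order of the pole of a general section of $\mathcal H$ along the preimage of $C$ in $X_0$. The transform $\mathcal H_0$ of $\mathcal H$ has class $n(-K_{X_0}+\lambda h)$, where
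\[
\lambda=-\tau+\sum c_C\varepsilon_C\deg C .
\]
So $\lambda<0$ if $c=0$. If $c>0$, fix $C$ with $\varepsilon=\varepsilon_C$ maximal. Then $\lambda<c\varepsilon$.

Write a general section of $\mathcal H$ as $\sum_{|i|\le n}\alpha_i\xi^{n+i}\zeta^{n-i}$, with $\alpha_i$ regular along $C$. The corresponding coefficients on $X_0$ have orders
\[
p_i=\operatorname{ord}\alpha_i+c_C(i+n\varepsilon),\qquad \min p_i=0 .
\]
It follows that $\varepsilon\le1$ and that $p_i\ge p_i/c_C\ge i+n\varepsilon$. Therefore
\begin{equation}\label{eq:mult}
\operatorname{mult}_\Gamma\mathcal H_0=\min(p_i+n-i)\ge n(1+\varepsilon).
\end{equation}

\paragraph{Step 3: the surface $x=0$.}
Since $Q$ is nonsingular, $E=(x=0)\subset X_0$ contains no component of a fibre. So it is the double plane branched in $Q$. Put $L=-K_{X_0}|_E$ and $\mathcal E=F_0/\o(e_1)x=\pi_*L$. The class $L+\lambda h$ is $\q$-effective. We claim that
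\begin{equation}\label{eq:E}
\lambda\ge0\quad\text{and}\quad\mathcal E=\o\oplus\o\ \text{ or }\ \o\oplus\o(-1).
\end{equation}

In the families $(5,1,1)$ and $(6,2,0)$, $E=\p^1\times\p^1$ and $L=\o(i,j)$ with $i\le j$. Computing $c_1(\mathcal E)$ gives $i+j=1$ and $i+j=0$ respectively. Hence $\lambda\ge-i\ge0$, and $c>0$. If $c=1$, then $\lambda<1$, so $i=0$. If $c=2$, then $V\not\subset\K x$, so $L$ has a section and again $i=0$. This gives \eqref{eq:E}.

In the family $(4,2,2)$, $E$ is a del Pezzo surface of degree 2, $c_1(\mathcal E)=0$ and $L\cdot h=2$. If $c=0$, then $L$ is big. The only big class of degree 2 is $h=-K_E$. Then $F'=\o(1)^2\oplus\o(-1)$ and $\nu=6>\kappa$, a contradiction. If $c=1$, then $V$ surjects onto $\langle y,z\rangle$ modulo $\K x$. So $\mathcal E=\o\oplus\o$, the class $L$ is a conic, and $\lambda\ge0$.

\paragraph{Step 4: the surface over $C$.}
By \eqref{eq:E}, we have $c>0$, $\varepsilon>0$ and $\lambda<2\varepsilon$. The curve $C$ is a line or a conic. Let $X_C\subset X_0$ be its preimage, and let $W$ be the kernel of $F_0|_C\to\o_\Gamma(-K_{X_0})$. Since $x$ does not vanish identically on $\Gamma$, the bundle $W$ injects into $\mathcal E|_C$. So both summands of $W$ have degree at most $0$.

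Projection from $\Gamma$ is a birational map $X_C\dashrightarrow\p(W)$. The equation of $X_C$ is a section of $\Sym^2F_0\otimes\det F_0^{-1}(3h)$. It has the form $w\,f_1+f_2$, where $w$ is a local coordinate that does not vanish on $\Gamma$, and $f_1,f_2$ are forms of degrees 1 and 2 on $\p(W)$. If $M$ is the tautological class, then $f_1$ has class $M-\det W+3h$. The inverse of the projection is defined outside the finite set $f_1=f_2=0$. It pulls back the ideal of $\Gamma$ to $(f_1)$, and $-K_{X_0}$ to $M+\operatorname{div}f_1$.

Let $n+b$ be the multiplicity in \eqref{eq:mult}, so $b\ge n\varepsilon$. As $\Gamma$ and $X_0$ are nonsingular, a general member of $\mathcal H_0$ lies in $I_\Gamma^{n+b}$. It therefore gives an effective divisor on $\p(W)$ of class
\[
(n-b)M+b\det W+(n\lambda-3b)h .
\]
But $n\lambda<2b$, and the summands of $W$ have degree at most 0. So this class has no sections, a contradiction.

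\section{Linking models over other surfaces}

By Lemma~\ref{lem:num}, we may now assume that $X$ is in the family $(5,1,1)$ and that $V$ has rank at least 2.

\subsection{Anticanonical pencils on $X$}

A general $X$ has the following two properties.
\begin{itemize}
\item[(G1)] Every tangent line of the conic $Q$ meets $\Delta$ in at least six distinct points.
\item[(G2)] The conic $Q$ touches $\Delta$ at seven distinct points. In other words, the unique section of $\eta(1)$ has simple zeros.
\end{itemize}
For (G1), a linear change of $y,z$ takes any tangent line to $l_0=0$. On this line $-\Delta=al_1^2-2b_1b_2l_1+b_1^2l_2$. This septic depends submersively on $(a,b_1,b_2)$ where $b_1$ does not vanish at $l_1=0$. Elsewhere it is $l_1^2$ times an arbitrary quintic. So the failure of (G1) for a given line has codimension 2, and the lines form a 1-parameter family. For (G2), put $(l_0,l_1,l_2)=(s^2,st,t^2)$; then $-\Delta=(tb_1-sb_2)^2$.

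\begin{lem}\label{lem:point}
Let $U\subset V_X$ have rank at least $2$. Suppose that the sextics $B(\varphi)$, for $\varphi\in U$, are all singular at a point $p$. Then, in suitable coordinates, $U$ is spanned by $z$ and at least one multiple $qx$ of $x$. Moreover:
\begin{itemize}
\item[(a)] $p\in\Delta$ if and only if $p\in l_0$;
\item[(b)] if $p\in\Delta$, and $B(z)$ has weight $\ge2i$ when $\Delta$ has weight $i$ and a transversal coordinate $u$ has weight $1$, then $l_0$ meets $\Delta$ at $p$ with multiplicity $\ge i$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose that $U$ contains $y$ and $z$ for some choice of coordinates. Their Gram determinant $a\Delta$ has multiplicity at least 4 at $p$, so $a$ is singular at $p$. Since $B(y)=al_2-b_2^2$ and $B(z)=al_0-b_1^2$, both $b_i$ vanish at $p$. Then $\Delta$ is singular at $p$, a contradiction. This proves the first statement. The rest follows from
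\begin{equation}\label{eq:gram}
l_0\Delta=Q\,B(z)-B(x,z)^2 .
\end{equation}
If the left side vanishes at $p$, then it is singular at $p$, which gives (a). If $l_0$ has weight $j<i$, then the initial form $u^j\Delta$ of the left side is a square, which is absurd.
\end{proof}

Recall that a double cover of a nonsingular surface has Du Val singularities if and only if its branch curve has simple singularities. For a branch curve in $|-2K|$ on a rational surface, this holds if and only if the cover is birational to a K3 surface.

\begin{lem}\label{lem:simple}
Let $\langle\varphi,\psi\rangle\subset\V$ be a pencil of rank $2$ whose branch curves are regular on a nonsingular surface. If a general branch curve has a nonsimple singularity, then one of the following holds.
\begin{itemize}
\item[($\alpha$)] The branch curves have a common double component.
\item[($\beta$)] They have a common point of multiplicity $\ge4$.
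\item[($\gamma$)] They all have weight $\ge6$ for some local coordinates of weights $1,2$.
\end{itemize}
The Gram determinant then has, respectively, a component of multiplicity $\ge4$, multiplicity $\ge8$, or weight $\ge12$. None of this happens for a pencil in $V_X$.
\end{lem}

\begin{proof}
Suppose that ($\alpha$) fails. Then the conic bundle $w^2=B(s\varphi+t\psi)$ has Du Val singularities over the generic point of every curve. By Bertini's theorem, the moving singular points of the branch curves are simple. The same argument on the blowup of a common triple point shows that an infinitely near triple point cannot move. So ($\beta$) or ($\gamma$) holds.

For a pencil in $V_X$, each case gives a common singular point. By Lemma~\ref{lem:point}, the Gram determinant is $q^2l_0\Delta$. This excludes ($\beta$). In case ($\alpha$) the double component is a line $C$. By Lemma~\ref{lem:point}(a), $C\ne l_0$ and $C$ meets $\Delta$ at a single point. By Lemma~\ref{lem:point}(b), $l_0$ is the tangent there, so $C=l_0$, a contradiction. In case ($\gamma$), both $l_0$ and $\Delta$ have weight 2. By \eqref{eq:gram}, the initial form of $l_0\Delta$ is a square. So $l_0$ is a flex tangent of $\Delta$, contrary to (G1).
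\end{proof}

The forms $B(\varphi)$, for $\varphi\in V$, are regular sections of $-2K_T$. We distinguish two cases, according to whether they are still regular as sections of $-2K_{\St}$.

\subsection{Case 1: the branch curves are regular on $\St$}

By Lemma~\ref{lem:witt} we may assume that $V\subset V_X$. Regularity along an exceptional curve of discrepancy $i$ over $\p^2$ means that the sextics vanish to order at least $2i$ along it. So Lemma~\ref{lem:point} applies, and $l_0$ passes through all the base points that lie on $\Delta$. Hence $\Delta\cdot N\ge7k-k$, and $6k<4K_S^2$. This leaves the types $(8,4)$, $(6,3)$ and $(5,3)$.

In these types the base points form a chain starting at a point $p$. Suppose that $j$ of them lie on $\Delta$. In type $(5,3)$ we have $j\ge2$, because $Z\cdot N=j-1$. In the other two, $j\ne1$ by Lemma~\ref{lem:sing}(b).

If $j=0$, then $\theta(qx,z)$ vanishes at the singular point of $S$ over $p$, by Lemma~\ref{lem:sing}(a). So the quintic $q^2l_0$ has multiplicity greater than 4 at $p$. Then $p\in l_0$, contrary to Lemma~\ref{lem:point}(a).

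Thus $j\ge2$ and $l_0=\ell$. By (G1), $\ell$ is an ordinary tangent of $\Delta$ at $p$. In types $(6,3)$ and $(5,3)$, give local coordinates $(u,\ell)$ the weights $(1,3)$. Then $B(z)$ has weight at least 6 and $\ell\Delta$ has weight 5. This contradicts \eqref{eq:gram}.

So $S=\p(1,1,2)$, with $\Delta_S\in|\o(12)|$. Let $R$ be the ruling through $o$.

\paragraph{A model on which $x$ is regular.}
Give $(u,\ell)$ the weights $(1,2)$. Sections of $\o_S(2i)$ are the plane forms of degree $2i$ and weight at least $2i$. Their order of vanishing at $o$ is the power of $\ell$ dividing them.

We have $Q(p)\ne0$. Otherwise $Q$ has weight 2, the initial form of $\ell\Delta$ is a square by \eqref{eq:gram}, and $p$ is a flex. It follows that $q$ has weight at least 2. By \eqref{eq:gram}, so does $B(x,z)$. Thus $q\in H^0(\o_S(2))$, and we can define a conic bundle over $S$ by
\[
X_0\colon\quad w^2=\ell^2\bigl(B(z)\,x^2-2B(x,z)\,xz+Q\,z^2\bigr).
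\]
Its coefficients lie in $\o_S(8)$, $\o_S(6)$ and $\o_S(4)$, and its discriminant is $\ell^5\Delta=\Delta_S$. Along a curve other than $\Delta_S$, its lattice is the only unimodular lattice that contains $x$ and $z$.

Let $q_0$ be the polar divisor of $x$ with respect to $F'$. It divides $q$. By Lemma~\ref{lem:lattice}, $X'$ is obtained from $X_0$ by elementary transformations along $q_0$, counted with multiplicity.

The 3-fold $X_0$ is singular along its fibre over $o$, and $X'$ is terminal. So $o\in q_0$. Next, over a punctured analytic neighbourhood of the vertex, both models are projectivised rank 2 bundles. The determinant in the local class group $\mathbb Z/2$ is trivial for $X_0$, and nontrivial for $X'$ by Lemma~\ref{lem:sing}(a). An elementary transformation along a curve changes the determinant by the class of that curve. So $\deg q_0$ is odd. Therefore $q_0=R$.

\paragraph{The surface over $\ell$.}
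We now work near $\ell\subset\St$. Let $\widehat X$ be the nonsingular conic bundle given by the lattice of $X$ along $\ell$ and the lattices of $X_0$ elsewhere. Let $\Sigma\subset\widehat X$ be the preimage of $\ell$, with fibre class $f$. By (G1), $\Sigma$ is nonsingular with five singular fibres, and the fibre over $R\cap\ell$ is nonsingular.

After trivialising $\o_S(2)$, the elements $x,z$ are sections of $-K_{\widehat X}$, and $\theta(x,z)$ is a local equation of $\ell$. So $x\wedge z$ has no zeros, and the base scheme $x=z=0$ is a reduced section $\gamma$ of $\Sigma\to\ell$. On $\Sigma$, the pencil is $\gamma$ plus a free pencil of sections $C$:
\[
-K_{\widehat X}|_\Sigma=-K_\Sigma-f=\gamma+C,\qquad C^2=0,\quad\gamma\cdot C=1,\quad\gamma^2=-3 .
\]

Let $\Gamma$ be the section over $R$ given by Lemma~\ref{lem:lattice}. Over $R$, the surface $z=0$ cuts out $\Gamma$ and its image under $w\mapsto-w$. This surface is nonsingular along $\gamma$, and $\gamma$ is transversal to the preimage of $R$. So at most one of these two sections meets $\gamma$. Applying the isometry $w\mapsto-w$ if necessary, we may assume that the point $P=\Gamma\cap\Sigma$ is not on $\gamma$.

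Let $\widehat X^+$ be the elementary transform of $\widehat X$ along $\Gamma$. The new surface $\Sigma^+$ over $\ell$ is the elementary transform of $\Sigma$ at $P$. The class $-K_{\Sigma^+}-f$ is the transform of $\gamma+C_P$, where $C_P$ is the member of the pencil through $P$. Each vertical component of $C_P$ has degree 1 on $\gamma+C$ and degree 0 on $C$, so it meets $\gamma$. Hence there is at most one such component. The transform of $\gamma+C_P$ is therefore a chain with self-intersections $(-2,-1)$ or $(-2,-1,-2)$. Both chains are negative semidefinite, so $-K_{\Sigma^+}-f$ is not big.

On the other hand, $\widehat X^+\dashrightarrow X'$ contracts only $\Sigma^+$, with discrepancy $\delta>0$. Restrict to $\Sigma^+$ the transform of a general member of a relatively very ample multiple of $-K_{X'}$. This shows that $-K_{\Sigma^+}-(1+\delta)f$ is $\q$-effective. It has positive degree on $f$, so adding $\delta f$ gives a big class. This contradiction finishes Case 1.

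\subsection{Case 2: the branch curves have a pole on $\St$}

Now $\St\ne T$, so the type is $(8,4)$, $(6,4)$ or $(9,6)$. Let $\varphi\in V$ be very general, and write $B\in|-2K_T|$ for its branch curve.

\begin{lem}\label{lem:K3}
The surface $\varphi=0$ is birational to a K3 surface, of Picard number $\rho\ge\sigma+2$.
\end{lem}

\begin{proof}
Take a general pencil in $V$, and suppose that its general member is not birational to a K3 surface. We show that, after multiplying the pencil by a function, its branch curves become plane sextics. This contradicts Lemmas~\ref{lem:witt} and~\ref{lem:simple}.

In types $(8,4)$ and $(6,4)$, blow up the first two base points and contract $\ell$. The result is $\F_0$ or $\F_2$, and it is dominated by $T$. We apply Lemma~\ref{lem:simple} on this surface. There $\theta$ is contained in an anticanonical divisor, $\Delta$ is singular only at $o$, and $\Delta$ avoids the $-2$-curve $\Theta$ of $\F_2$. Because of the pole, a general branch curve is not singular at $o$.

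An anticanonical divisor has multiplicity at most 4 away from $\Theta$. On $\Theta$ it has multiplicity at most 6, with equality only for $2\Theta+4C$ where $C$ is a ruling, and that divisor has weight at most 10. This excludes ($\beta$) and ($\gamma$). In case ($\alpha$) the double component is a ruling of $\F_2$ that misses $o$. The branch curves are then plane octics with a common double line, and we divide by the equation of that line.

In type $(9,6)$, $\theta$ is a line. The singularities of $\Delta_S$ are three 5-fold points, at the base points of the inverse transformation. So only ($\gamma$) can occur, and only at two of these points that are infinitely near. The branch curves then pull back to forms of degree 12 on the original plane, all divisible by the sixth power of a contracted line. We divide the pencil by the cube of that line. This proves the first statement.

Let $D\in|-K_Y|$ be the divisor of $\varphi$. It is connected, and one component is birational to a K3 surface. Adjunction on the normalisation of this component shows that $D$ is irreducible and normal, with Du Val singularities. Under a local $\q$-smoothing of $Y$, the surface $D$ passes through each basket point and has Milnor number at least $r-1$ there. By semicontinuity, the minimal resolution of $D$ has at least $\sigma$ exceptional curves.

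Finally, $\Cl Y$ restricts to $D$ with numerical rank 2. Indeed, a class $G$ that is numerically trivial on $D$ has $GK_Y^2=G^2K_Y=0$. By the Hodge index theorem it is torsion on a general very ample divisor of $\Yb$. The restriction of $\Cl\Yb$ to such a divisor is injective \cite{RS}.
\end{proof}

\begin{lem}\label{lem:count}
$\nu+\rho\le8$. If $S=\p(1,1,2)$ and $\Delta_S\in|\o(12)|$, then $\nu+\rho\le7$.
\end{lem}

\begin{proof}
The pair $(T,\Delta)$ determines the plane model of $\Delta$, so it has finitely many automorphisms. The curve $B$ determines $\varphi$ up to scale, by the argument of Lemma~\ref{lem:witt}, because $-2K_S-\Delta_S$ is not effective. As $X$ is very general, the triple $(T,\Delta,B)$ spreads out to a family with at least $25+\nu-1$ moduli. By the Torelli theorem for K3 surfaces, the pairs $(T,B)$ in this family have at most $20-\rho$ moduli.

Fix $(T,B)$. Factor $\St\to T$ into blowups, and stop at the first exceptional curve $G$ along which $B(\varphi)$ has a pole. The earlier centres are singular points of the successive branch curves. So the surface obtained depends on at most 2 parameters, and we fix it too. Let $\widehat D$ be the minimal resolution of its double cover. The 2-form of the K3 surface is anti-invariant, and its divisor on $\widehat D$ is the pullback of $G$. By Section~\ref{sec:base}, $\Delta\cdot G\ge5$. Choose an effective divisor $\Lambda\le G|_\Delta$ of degree~5.

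The \'etale double cover of $\Delta$ maps equivariantly to $\widehat D$, birationally onto its image. The dimension of a family of such images is at most the number of invariant sections of the normal sheaf modulo torsion, at a general member \cite[XXI.9]{ACG}. Contracting with the 2-form embeds these sections in $H^0(\Delta,K_\Delta\otimes\eta(-\Lambda))$. This space has dimension $9+h^0(\eta(\Lambda))$. Altogether,
\[
24+\nu\le(20-\rho)+2+9+h^0(\eta(\Lambda)).
\]
A nonsingular septic has gonality 6, so $h^0(\eta(\Lambda))\le1$. In the second case of the statement, $\eta(\Lambda)=\eta(h-2p)$, and this has no sections by (G2).
\end{proof}

\paragraph{Proof of Proposition~\ref{pro:main}.}
Only Case 2 remains. The two lemmas give $\nu+\sigma\le6$, so $\nu\ge3$ by Lemma~\ref{lem:num}(a). By Lemma~\ref{lem:num}(c), $S$ is the cone, $\Delta_S\in|\o(12)|$, and $-K_{X'}-\pi^*\o(1)$ is effective. Hence $\nu+\sigma\le5$, and $-K_Y^3>1$ by Lemma~\ref{lem:num}(b).

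By Lemma~\ref{lem:sing}(a), $X'$ has two points $\frac12(1,1,1)$ over the vertex. Since $-K_Y$ is nef, discrepancies over $Y$ are at most those over $X'$. So there are two exceptional divisors over $Y$ with discrepancy less than 1, and $\sigma\ge2$. Then $\nu=3$ and $\sigma=2$, and \eqref{eq:RR} gives $-K_Y^3\le1$, a contradiction. \qed

\section{Rigid and nonrigid members}

\subsection{General members}

\paragraph{Proof of Theorem~\ref{thm:all} and Theorem~\ref{thm:7}(a).}
Suppose that $d_1+d_3\ge6$, that is, $e_2\le0$. Every section of $-nK_X-n'h$ with $n'>0$ is divisible by $x$, so $(\ast)$ holds.

We pass from very general to general members. The Fano 3-folds $\Yb$ are bounded \cite{KMMT}. Stratify a bounding family and make finite base changes, so that it has a simultaneous resolution. Since $H^2(\o)=0$, we may assume that the rank of the class group is constant. By Noetherian induction, we may also assume that the finitely many small modifications and contractions of the generic fibre restrict to those of each fibre.

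Thus the conic bundles $X'/S$ arising from the $\Yb$ form finitely many algebraic families. Their ramification data and adjoint maps vary constructibly. The ramification data determine a conic bundle over a rational surface up to square equivalence \cite{AM}. So the matrices $A$ for which $X$ has a linking model form a constructible set. By Proposition~\ref{pro:main} this set is not dense. By Lemma~\ref{lem:link}, a general $X$ is rigid.

If $d_1+d_3\le4$, then $-K_X-h$ is mobile and $(\ast)$ fails. There are seven such families, and their general members are known to be nonrigid.
\begin{itemize}
\item $(1,1,1)$ is also a $\p^1$-bundle over $\p^2$.
\item $(3,1,1)$ contracts to a cubic 3-fold, and $(4,2,0)$ to a quartic double solid with one node.
\item $(2,2,0)$, $(3,3,1)$ and $(4,4,0)$ have del Pezzo fibrations given by $x:y$, after a flop in the second case \cite[\S3.4.3]{BCZ}.
\item $(2,2,2)$ has a second conic bundle structure, whose discriminant is not isomorphic to $\Delta$ \cite{Ver}. \qed
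\end{itemize}

\subsection{Family $(5,1,1)$: some special members are nonrigid}

\paragraph{Proof of Theorem~\ref{thm:7}(b).}
Take $l_0,l_1,l_2$ linearly independent. Put $\ell=l_0$, and fix $p\in\ell\setminus Q$. Give local coordinates $(u,\ell)$ at $p$ the weights $(1,2)$. Let $a$ be a general quintic of weight at least 4, let $b_1$ be a general cubic of weight at least 3, and let $b_2$ be a general cubic.

Away from $p$ the values of $a,b_1,b_2$ are unconstrained. So there $X$ is nonsingular by Bertini's theorem, and $A$ has rank at least 2. Hence $\Delta$ is nonsingular away from $p$. At $p$, the initial form of $\Delta$ is $-b_2(p)^2\ell$. So $\Delta$ and $X$ are nonsingular everywhere. As $X$ is ample in the scroll, it is a standard conic bundle.

The sextics
\[
\alpha=a\ell-b_1^2,\qquad\beta=\ell^2(b_1l_1-b_2\ell),\qquad\gamma=\ell^4Q
\]
form the Gram matrix of the anticanonical pencil $\langle z,\ell^2x\rangle$. All three have weight at least 6, so they are sections of $\o(6)$ on the cone $S=\p(1,1,2)$ associated with $(p,\ell)$. Thus $X$ is birational to the double cover
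\[
X'\colon\quad w^2=\alpha s^2+2\beta st+\gamma t^2
\]
of $S\times\p^1$. Its discriminant over $S$ is $\alpha\gamma-\beta^2=\ell^5\Delta=\Delta_S$. This curve avoids the vertex and is singular only at $o$, and $\alpha(o)\ne0$.

So the singularities of $X'$ are two points $\frac12(1,1,1)$ over the vertex and an isolated $cA$ point over $o$. In particular $X'$ is terminal. The preimage of every irreducible curve of $S$ is irreducible, so $\Cl X'$ has rank~2. As $X'$ is finite over $S\times\p^1$, it is $\q$-factorial of Picard rank 2. Finally $-K_{X'}$ is the pullback of $\o(1,1)$, which is ample. Therefore $X'\to\p^1$ is a Mfs. Its fibres are sextics in $\p(1,1,2,3)$, that is, del Pezzo surfaces of degree 1. \qed

\appendix

\section{Counting moduli}

The notation of this Appendix is independent of the rest of the paper. Let $Y$ be a terminal 3-fold with $-K_Y$ ample, not necessarily $\q$-factorial. Put $\nu=h^0(-K_Y)$ and $\rho=\operatorname{rk}\Cl Y$, and put $\sigma=\sum(r-1)$, summed over the basket. Let $-\mathfrak h$ be the coefficient of $u^2v$ in the Hodge--Deligne polynomial of $Y$.

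\begin{pro}\label{pro:moduli}
Suppose that $H^0(T_Y)=0$ and that $Y$ is a very general member of an algebraic family with $m$ moduli. Then $m\le\mathfrak h+21-\rho-\nu-\sigma$.
\end{pro}

When $Y$ has quotient singularities and a quasismooth K3 elephant, this follows from the formula of Brown and Fatighenti \cite[Theorem 1]{BF}. We can assume neither. The sheaves used below come from the smoothing theory of \cite{NS,San}.

\subsection{Vanishing}

Let $f\colon W\to Y$ be a log resolution that is an isomorphism over the nonsingular locus, with reduced exceptional divisor $E$. For $D$ a multiple of $K=K_Y$, put
\[
\Omega(D)=\Omega^2_W(\log E)(\lceil f^*D\rceil-E),\qquad a(D)=\chi(W,\Omega(D)).
\]
Locally, $Rf_*\Omega(D)$ is an eigenspace of the Du Bois complex $\underline\Omega^2$ of the index~1 cover.

The family has a simultaneous log resolution near $Y$, so its Kodaira--Spencer map takes values in $H^1(T_W(-\log E))$. We have $T_W(-\log E)\subset\Omega(-K)$, with equality outside $E$. A first order deformation of $Y$ is determined by its restriction to the nonsingular locus. Hence $m\le h^1(\Omega(-K))$.

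Steenbrink's theorem \cite{Ste} says that $H^q(\Omega^p(\log E)(-E)\otimes L)=0$ for $p+q>3$, when $L$ is the pullback to a resolution of an ample line bundle. Apply it to the $n$-fold cyclic cover of $Y$ branched in a general member of a very ample system $|-nK|$. On this cover, $-K$ pulls back to an ample line bundle. Taking invariants gives $H^2(\Omega(-K))=H^3(\Omega(-K))=0$. Also $H^0(\Omega(-K))\subset H^0(T_Y)=0$. Therefore
\begin{equation}\label{eq:A1}
m\le-a(-K).
\end{equation}

Now replace $Y$ by a small modification that is analytically $\q$-factorial \cite{Kaw}. This is a compact algebraic space. The numbers $a(D)$ do not change, since $\underline\Omega^2$ satisfies descent and vanishes on curves. Neither do $\nu$, $\rho$, $\mathfrak h$ and the basket. The links of the singular points are now rational homology spheres. So the cohomology of $Y$ is pure, with $b_4=b_2=\rho$, and
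\begin{equation}\label{eq:A2}
a(0)=\rho-\mathfrak h .
\end{equation}
Let $n$ be the number of non-Gorenstein points of $Y$, and $N$ the number of points in the basket.

\subsection{The sum $a(-K)+a(K)$}

For every line bundle $L$ on $W$, Riemann--Roch gives
\[
\sum_p(-1)^p\chi\bigl(\Omega^p_W(\log E)\otimes L\bigr)=c_3\bigl(T_W(-\log E)\bigr)=e(W\setminus E).
\]
Take $L=\lceil f^*D\rceil-E$. The four terms on the left are as follows.
\begin{itemize}
\item For $p=0$ we get $\chi(Y,D)-n_D$, where $n_D$ is the number of singular points at which $D$ is Cartier.
\item For $p=2$ we get $a(D)$, and for $p=3$ we get $-\chi(Y,K+D)$.
\item For $p=1$, Serre duality gives $\chi(\Omega^2_W(\log E)(\lfloor-f^*D\rfloor))$.
\end{itemize}
The last number is $a(-D)$ plus a sum of local terms. Each is an eigenspace of $\sum_q(-1)^q\operatorname{Gr}^2_FH^{2+q}$ of the link of an index 1 cover. For an isolated cDV point, the link has $H^2$ of type $(1,1)$ and $H^4=0$. So only $q=1$ contributes, and the local terms are $\le0$. They vanish if $D=0$. Thus
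\[
a(D)+a(-D)\ge e(W\setminus E)-\chi(Y,D)+n_D+\chi(Y,K+D),
\]
with equality for $D=0$. Comparing $D=-K$ with $D=0$ gives
\begin{equation}\label{eq:A3}
a(-K)+a(K)-2a(0)\ge3-\nu-n .
\end{equation}

\subsection{The difference $a(-K)-a(K)$}

Regard $Y$ as an orbifold, whose charts are the index 1 covers $(\phi=0)\subset\C^4$ with their $\mu_r$-actions. By the classification of terminal points \cite[\S6]{YPG}, $\phi$ has the same weight $e$ as one of the coordinates, and the other three have weights $1,c,-c$. The tangent complex $\mathbb T$ is perfect, with cohomology sheaves $T$ and $T^1$. Its virtual character at a point is that of a 3-dimensional tangent space with coordinate weights $1,c,-c$.

In the orbifold Riemann--Roch formula \cite{BFQ}, the local contributions depend only on the analytic germs, and they are linear in the character. For line bundles they are those of the basket \cite[\S\S9--10]{YPG}. So we may compute on the basket for $\mathbb T$ as well:
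\begin{align*}
\chi(\mathbb T)-\chi(\mathbb T(2K))={}&\tfrac32(-K^3+Kc_2)\\
&+\sum\frac1r\sum_{\zeta^r=1,\,\zeta\ne1}
\frac{(\zeta^{-1}+\zeta^c+\zeta^{-c})(1-\zeta^2)}{(1-\zeta)(1-\zeta^c)(1-\zeta^{-c})}.
\end{align*}
The inner sum equals $\frac12(r^2-1)-\frac32b(r-b)-r+2$, where $bc\equiv1\bmod r$. We have $-K^3=2(\nu-3)+\sum b(r-b)/r$ and $-Kc_2=24-\sum(r-1/r)$. Substituting gives
\begin{equation}\label{eq:A4}
\chi(\mathbb T)-\chi(\mathbb T(2K))=3\nu-45+2\sigma+N .
\end{equation}

On a chart, $\underline\Omega^2\otimes\omega^{-1}$ has $\mathcal H^0=T$ and $\mathcal H^2=0$, and its $\mathcal H^1$ is a submodule of $T^1$ \cite[\S2]{FL}. So $T^1/\mathcal H^1$ is a quotient ring $R$ of the Tjurina algebra, with generator of weight $-e$. A generator of $\omega$ has weight 1. Writing $R_i$ for the part of weight $i$, we get
\[
a(-K)-a(K)=\chi(\mathbb T)-\chi(\mathbb T(2K))+\sum_{\text{points}}(\dim R_e-\dim R_{e-2}).
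\]

\begin{lem}
At a point whose basket has $k\ge1$ elements, $\dim R_{e-2}-\dim R_e\le k-1$.
\end{lem}

\begin{proof}
This is trivial if $r=2$. In the other cases we bound the cokernel of a multiplication map $R_e\to R_{e-2}$.

For $cA/r$, $\phi=xy+g(z^r,t)$, where $z$ has weight 1. Then $R$ is a quotient of $\C\{z,t\}$, and $R_{-2}=z^{r-2}R_0$.

For $cAx/4$, $\phi=x^2+y^2+g(z^2,t)$, with weights $(1,3,1,2)$, and $g(0,t)$ has order $2k-1$. Then $R_0/z^2R_2$ is spanned by $t^{2i}$ with $0\le i<k-1$.

For $cD/3$, $\phi=t^2+g(x,y,z)$, with weights $(2,1,1,0)$, and $k=2$. We may assume that $g(x,y,0)$ has initial form $x^3+y^3$. Then $R_1/zR_0$ is spanned by $y$.
\end{proof}

\paragraph{Proof of Proposition~\ref{pro:moduli}.}
By the lemma and \eqref{eq:A4},
\[
a(-K)-a(K)\ge3\nu-45+2\sigma+n .
\]
Adding \eqref{eq:A3} gives $a(-K)\ge a(0)+\nu+\sigma-21$. Now apply \eqref{eq:A1} and \eqref{eq:A2}. \qed

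\end{document}
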